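# The Hall–Paige theorem for any number of orthogonal Latin squares, and the existence of cyclic Steiner 2-designs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Hall–Paige theorem says that the Cayley table of a finite group has an orthogonal mate if and only if its Sylow 2-subgroups are trivial or non-cyclic. We prove that, in sufficiently large groups, the same condition gives any prescribed number of mutually orthogonal Latin squares based on the group. More generally, for each fixed $k$ we determine exactly when a large group has a $(G,k;\lambda)$ difference matrix, and exactly when it has a $(G,k,\lambda)$ difference family. We also prove that cyclic Steiner systems $S(2,k,v)$ exist for all large $v\equiv1,k\pmod{k(k-1)}$. The classification of finite simple groups is not used.

## 1. Introduction

Let $G$ be a group of order $n$. A **$(G,k;\lambda)$ difference matrix** is a list of $\lambda n$ columns $x\in G^k$ such that, for all $i\ne j$, the quotient $x_i^{-1}x_j$ takes each value in $G$ exactly $\lambda$ times.

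When $\lambda=1$ we may normalise the columns to be $(1,\theta_2(t),\dots,\theta_k(t))$ for $t\in G$, with $\theta_2(t)=t$. The arrays $L_i(g,t)=g\theta_i(t)$ are then $k-1$ mutually orthogonal Latin squares *based on $G$*: each is the Cayley table with its columns permuted. Equivalently, $G$ has $k-2$ pairwise orthogonal orthomorphisms. How large $k$ can be is a central question of the subject [10].

### Previous results

The case $k=3$, $\lambda=1$ is the Hall–Paige conjecture [13]. It was proved by Wilcox [24], Evans [9] and Bray, with the last step published by Bray, Cai, Cameron, Spiga and Zhang [1]. For large groups, Eberhard, Manners and Mrazović [6] counted the solutions asymptotically, and Müyesser and Pokrovskiy [16] proved a version for random-like subsets. All these results concern $k=3$.

For $k=4$, Ge [12] treated cyclic groups of odd order $n\ge5$ with $\gcd(n,27)\ne9$, and Pan and Chang [18] treated non-cyclic abelian groups. For $k=5$ there are partial results for abelian groups [17]. For general $k$, the known constructions need special structure. Examples are groups whose order has no prime factor below $k$, elementary abelian groups, and extensions of such groups [2, 10]. To our knowledge, existence in all large groups was open for $k=4$, even for cyclic groups of odd order.

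The *differences* of a set $B\subseteq G$ are the elements $x^{-1}y$ with $x,y\in B$ distinct, counted with multiplicity. A **$(G,k,\lambda)$ difference family** is a list of $k$-subsets whose differences cover each non-identity element exactly $\lambda$ times. Wilson [25] proved existence in the additive groups of large finite fields.

A Steiner system $S(2,k,v)$ is *cyclic* if it admits $\mathbb Z_v$ acting regularly on its points. Existence was settled for $k=3$ by Peltesohn in 1939 [19], and for $k=4$ by Zhang, Feng and Wang in 2022 [26]. For arbitrary fixed $k$ and all large $v$, Chee [3] recently obtained cyclic packings covering a $1-o(1)$ proportion of the pairs.

### New results

In the following theorems $k\ge3$ is fixed, and "sufficiently large" depends only on $k$.

**Theorem A.** *Let $G$ be a sufficiently large finite group and let $\lambda\ge1$. A $(G,k;\lambda)$ difference matrix exists if and only if $\lambda$ is even or the Sylow 2-subgroups of $G$ are trivial or non-cyclic.*

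Thus the maximum number of mutually orthogonal Latin squares based on $G$ tends to infinity along the groups satisfying the Hall–Paige condition. Necessity in Theorem A is known [5, 13]. Some size assumption is needed, since $\lambda=1$ forces $k\le n$ when $n>1$.

**Theorem B.** *Let $G$ be a group of sufficiently large order $n$ and let $\lambda\ge1$. A $(G,k,\lambda)$ difference family exists if and only if*

1. *$k(k-1)$ divides $\lambda(n-1)$, and*
2. *$8$ divides $\lambda n$ whenever $k$ is odd and $G$ has a subgroup of index 2.*

A $(v,k,1)$ *optical orthogonal code* is a family of $k$-subsets of $\mathbb Z_v$ all of whose differences are distinct.

**Theorem C.** *Let $v$ be sufficiently large.*

1. *A cyclic $S(2,k,v)$ exists if and only if $v\equiv1$ or $k\pmod{k(k-1)}$.*
2. *The largest $(v,k,1)$ optical orthogonal code has size $\lfloor (v-1)/(k(k-1))\rfloor$, unless $k$ is odd, $v\equiv2\pmod{k(k-1)}$ and $v\equiv4,6\pmod 8$. In that case its size is one less.*

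All three follow from one decomposition theorem, Theorem D below. We do not compute the thresholds.

### Method

We use the absorption scheme of Delcourt and Postle [4], as presented by Keevash [14]. Our local gadget adapts Keevash's clique exchanges. The use of a sparse template goes back to Montgomery [15]. Absorption in groups, using short products of commutators, was developed for $k=3$ in [16].

The main new ingredient is the construction of the absorber in Sections 3 and 4. We first express every possible leftover as a signed sum drawn from one short list of blocks. A superconcentrator then turns these signed sums into perfect matchings of a sparse auxiliary hypergraph. Finally, we show that every such hypergraph can be simulated inside the group.

Besides the Chernoff and McDiarmid inequalities and standard group theory, we use two published results.

**Superconcentrators** (Valiant [22]; see also Pippenger [20]). *For each $t$ there is an acyclic digraph with $O(t)$ nodes and arcs, having $t$ designated sources (inputs) and $t$ designated sinks (outputs), with the following property. For every $s\le t$, any $s$ inputs can be joined to any $s$ outputs, in some order, by $s$ vertex-disjoint directed paths.*

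**Nibble theorem** (Ehard, Glock and Joos [7, Theorem 1.2], with constant weight function). *For $r\ge2$ and $0<\delta<1$ there is $\varepsilon>0$ such that the following holds for large $\Delta$. Suppose an $r$-uniform hypergraph has degrees at most $\Delta$, codegrees at most $\Delta^{1-\delta}$, and $m$ hyperedges, where $\Delta^{1+\delta}\le m\le\Delta^3$. Then it has a matching of size at least $(1-\Delta^{-\varepsilon})m/\Delta$.*

## 2. The decomposition theorem

Put $r=\binom k2$. Write $G^{\rm ab}=G/G'$ additively, and let $\bar g$ denote the image of $g$.

For distinct $i,j\in[k]$ and $g\in G$, introduce an **edge** $[g]_{ij}$, with the convention $[g]_{ij}=[g^{-1}]_{ji}$. The set $E$ of edges splits into $r$ **classes** of size $n$, one for each pair $\{i,j\}$.

A **point** is a pair $(i,x)\in[k]\times G$, with *part* $i$ and *label* $x$. Points $(i,x)$ and $(j,y)$ in different parts *span* the edge $[x^{-1}y]_{ij}$. Each $x\in G^k$ defines a **block**
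$$\langle x\rangle=\{[x_i^{-1}x_j]_{ij}:i<j\}.$$
Two tuples define the same block exactly when one is a left translate of the other. Each edge lies in $n^{k-2}$ blocks. Two edges from different classes lie together in exactly $n^{k-3}$ blocks.

We identify sets of edges with vectors in $\mathbb Z^E$, and write $\|u\|=\sum_e|u(e)|$. A vector is **decomposable** if it is a sum of blocks, with repetition allowed. Define
$$m_{ij}(u)=\sum_g u([g]_{ij})\in\mathbb Z,\qquad \sigma_{ij}(u)=\sum_g u([g]_{ij})\,\bar g\in G^{\rm ab}.$$
Call $u$ **balanced** if all $m_{ij}(u)$ are equal. Call it **divisible** if, in addition, there are $y_1,\dots,y_k\in G$ with $\sigma_{ij}(u)=\bar y_j-\bar y_i$ for all $i\ne j$. The divisible vectors form a group containing every block.

Fix a set $Z=Z^{-1}\subseteq G$ containing $1$. Two labels $x,y$, or points with these labels, are **separated** if $x^{-1}y\notin Z$. The edge $[g]_{ij}$ is **clean** if $g\notin Z$. A block is clean if all its edges are.

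A function $w:E\to\mathbb Z_{\ge0}$ is **$(Z,p,h,\eta)$-typical** if it is supported on clean edges and
$$\left|\frac1n\sum_{y\in G}\prod_{a=1}^s w([x_a^{-1}y]_{i_aj})-p^s\right|\le\eta\tag{1}$$
for every $j$, every $1\le s\le h$, and all pairwise separated points $(i_1,x_1),\dots,(i_s,x_s)$ outside part $j$.

**Theorem D.** *For $k\ge3$ and $C\ge1$ there are $h,n_0$ and $\eta>0$ such that the following holds. Let $|G|=n\ge n_0$, $|Z|\le\log n$ and $1/C\le p\le C$. Then every divisible $(Z,p,h,\eta)$-typical function $w:E\to\mathbb Z_{\ge0}$ with $w\le C$ is decomposable.*

We prove this in Sections 3–6, taking $h=h(k)\ge k$ from Lemma 5. If no $\eta$ and $n_0$ worked, there would be a sequence of counterexamples with $n\to\infty$ and $\eta\to0$. We may therefore assume $\eta=o(1)$, and we then say simply *typical*. Implied constants depend only on $k$ and $C$.

Each edge occurs in at most $s$ summands of (1). So typicality survives changing $w$ on $o(n)$ clean edges, provided $w$ stays bounded and non-negative.

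**Lemma 1 (extension).** *There is a constant $c>0$ with the following property. Take at most $h$ pairwise separated points outside part $j$, and sets $U\subseteq E$ and $Y\subseteq G$ of size at most $cn$. Then there is $y\notin Y$ such that the edges spanned by $(j,y)$ and the given points are distinct and lie in $\operatorname{supp}w\setminus U$.*

*Proof.* By (1), at least $\frac12C^{-2h}n$ values of $y$ put all these edges in $\operatorname{supp}w$. The sets $U$ and $Y$ exclude at most $(h+1)cn$ values. The edges are distinct because the given points have distinct labels. ∎

## 3. Signed sums and a sparse template

**Lemma 2 (filling).** *Every divisible vector $u$ supported on clean edges is a signed sum of $O(\|u\|+\log n)$ clean blocks.*

*Proof.* Each auxiliary group element chosen below has to avoid only $O(|Z|)$ values, so all choices are possible.

Subtract a multiple of a clean block to make every $m_{ij}$ zero. The resulting vector has $\sigma_{ij}=\bar y_j-\bar y_i$ for some $y\in G^k$. Choose $x$ so that $\langle x\rangle$ and $\langle y_1x_1,\dots,y_kx_k\rangle$ are both clean. Add the first block and subtract the second. Now every $m_{ij}$ and $\sigma_{ij}$ vanishes. We have used $O(\|u\|+1)$ blocks, and the new vector has norm $O(\|u\|+1)$.

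We can therefore treat each class separately. Fix $i,j$ and omit these subscripts. Write $u_1\approx u_2$ if $u_1-u_2$ is a signed sum of $O(1)$ clean blocks. We claim that
$$[x]-[y]+[z]-[xy^{-1}z]\approx0\tag{2}$$
whenever the four edges are clean. Consider the four tuples with $i$th coordinate in $\{1,yx^{-1}\}$ and $j$th coordinate in $\{y,z\}$. Give them the same remaining coordinates, chosen so that all four blocks are clean. In the alternating sum of these blocks, all edges outside the class $\{i,j\}$ cancel. What remains is (2).

For each $g\in G$, choose $t$ with $t,gt\notin Z$ and put $D(g)=[gt]-[t]$. By (2), a different choice of $t$ gives the same vector up to $\approx$. Choosing $t$ with $t,g't,gg't\notin Z$ therefore gives
$$D(gg')\approx D(g)+D(g').\tag{3}$$
Also $D(1)=0$, so $D(g^{-1})\approx-D(g)$. Hence $D(g)\approx0$ whenever $g$ is a commutator.

Every $g\in G'$ is a product of $\ell=\lceil\log_4n\rceil$ commutators (compare Gallagher [11]). Indeed, by Frobenius's formula the number of such representations is
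$$n^{2\ell-1}\sum_{\chi\in{\rm Irr}(G)}\frac{\chi(g)}{\chi(1)^{2\ell-1}}.$$
The linear characters contribute at least $1$ to the sum. The others contribute, in absolute value, at most $4^{-\ell}\sum_{\chi(1)>1}\chi(1)^2<1$. So for $g\in G'$, the vector $D(g)$ is a signed sum of $O(\log n)$ clean blocks.

The part of our vector in the chosen class has the form $\sum_{a=1}^m([g_a]-[g'_a])$. Here $m=O(\|u\|+1)$, all the edges are clean, and $g=\prod_a g_a(g'_a)^{-1}$ lies in $G'$. Each term satisfies $[g_a]-[g_a']\approx D(g_a(g_a')^{-1})$. By (3), the sum differs from $D(g)$ by a signed sum of $O(m)$ clean blocks. ∎

A family in an abelian group is *dissociated* if its subset sums are distinct. If $S$ is a maximal dissociated subfamily of a finite family, then every member of the family is a $\{0,\pm1\}$-combination of $S$. Indeed, adding a further member to $S$ creates two equal subset sums, and exactly one of them involves that member.

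**Lemma 3.** *Let $R$ be a non-empty set of clean edges. There is a list $Q$ of $O(|R|\log^3n)$ clean blocks, with repetition allowed, such that every divisible set $L\subseteq R$ is a $\{0,\pm1\}$-combination of $Q$.*

*Proof.* The homomorphism $\theta=(m_{ij},\sigma_{ij})_{i<j}$ takes at most $(n+1)^rn^r$ values on subsets of $E$. Choose a maximal $S\subseteq R$ such that $(\theta(e))_{e\in S}$ is dissociated. Then $|S|=O(\log n)$.

For each $e\in R\setminus S$, subtract from $e$ a $\{0,\pm1\}$-combination of $S$ to obtain a vector $u_e\in\ker\theta$. This vector is divisible and has norm $O(\log n)$.

Let $\mathcal V$ be the set of divisible vectors supported on $S$ whose entries have absolute value at most $|R|$. For every divisible $L\subseteq R$,
$$L-\sum_{e\in L\setminus S}u_e\in\mathcal V.$$
Let $\mathcal V_0$ be a maximal dissociated subset of $\mathcal V$, and let $d=|\mathcal V_0|$. Counting subset sums gives $2^d\le(2d|R|+1)^{|S|}$, so $d=O(\log^2n)$.

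Every divisible $L\subseteq R$ is now a $\{0,\pm1\}$-combination of the vectors $u_e$ and the members of $\mathcal V_0$. Apply Lemma 2 to each of these vectors, and concatenate the resulting lists of blocks. Each $u_e$ costs $O(\log n)$ blocks, and each member of $\mathcal V_0$ costs $O(|R|\log n)$. ∎

**Lemma 4 (template).** *Let $R$ be a non-empty set of clean edges. There are an $r$-uniform hypergraph $\mathcal H$ with $O(|R|\log^3n)$ vertices and hyperedges, a map $\pi$ from $V(\mathcal H)$ to the clean edges, and vertices $z_e$ with $\pi(z_e)=e$ for $e\in R$, such that:*

1. *$\pi$ maps each hyperedge bijectively onto a clean block;*
2. *$\mathcal H-\{z_e:e\in L\}$ has a perfect matching for every divisible $L\subseteq R$.*

*Proof.* Say that a vertex or hyperedge lies *over* its image under $\pi$.

*Selectors.* Let $T$ be a set of $t$ vertices over a clean edge $e$, and let $s\le t$. We add $O(t)$ vertices and hyperedges with the following property. For every $s$-subset $I\subseteq T$, some matching of new hyperedges covers exactly $I$ and all the new vertices.

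Fix a clean block $q\ni e$. Take a superconcentrator with input set $T$, and mark $s$ of its outputs. For each input $x$ put $x^+=x$. For each other unmarked node $x$, create a vertex $x^+$ over $e$. For each non-input node $y$, create a set $y^-$ of $r-1$ vertices mapping bijectively onto $q\setminus\{e\}$. Add the hyperedges

- $\{x^+\}\cup y^-$ for each arc $x\to y$;
- $\{y^+\}\cup y^-$ for each unmarked non-input node $y$.

Given $I$, join it to the marked outputs by disjoint paths. Use the hyperedges of the first kind along these paths, and those of the second kind at all non-input nodes off the paths. This is the required matching.

*The template.* Take $Q$ from Lemma 3 and put $a=\sum_{q\in Q}q\in\mathbb Z^E$. Start with pairwise disjoint hyperedges, two over each member of $Q$. For each $e\in R\cup\operatorname{supp}a$, add a vertex $z_e$ over $e$. There are now $2a(e)+1$ vertices over each such $e$; call their set $T_e$. Attach to $T_e$ a selector with $s=a(e)+1$. The total size is $O(|Q|+|R|)$.

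Let $L\subseteq R$ be divisible, and write $L=\sum_{q\in Q}\epsilon_qq$ with $\epsilon_q\in\{0,\pm1\}$. Use $1-\epsilon_q$ of the two initial hyperedges belonging to $q$. Together these cover $a(e)-L(e)$ vertices of $T_e$. A further $L(e)$ vertices of $T_e$ have been deleted. So exactly $a(e)+1$ remain, and the selectors complete the perfect matching. ∎

## 4. The absorber

We first construct a gadget independent of $G$. In the next lemma, graphs are ordinary graphs with $k$ numbered parts, and a *clique* has one vertex in each part.

A **flower** consists of a central clique $K$ and, for each edge $e$ of $K$, a clique $K_e$. Each $K_e$ meets $K$ exactly in the two ends of $e$, and the sets $V(K_e)\setminus e$ are pairwise disjoint. Put $P_e=E(K_e)\setminus\{e\}$ and $P=\bigcup_eP_e$.

**Lemma 5.** *One can add vertices to a flower, making $h=h(k)$ vertices in all, and choose a $k$-partite edge set $B$ such that:*

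1. *each edge of $B$ has an end outside the flower;*
2. *both $B$ and $B\cup P$ are edge-disjoint unions of cliques.*

*Proof.* Fix a prime $\ell\ge k$. Let $\Omega$ be the complete $k$-partite graph on $[k]\times\mathbb F_\ell$. Each polynomial $f$ over $\mathbb F_\ell$ defines a clique $\{(i,f(i)):i\in[k]\}$. The polynomials of degree at most one give a clique decomposition $\mathcal D$ of $\Omega$. The monic quadratics give another, $\mathcal D'$. A member of $\mathcal D$ and a member of $\mathcal D'$ share at most two vertices.

Attach a copy of $\Omega$ to the flower by identifying a member of $\mathcal D$ with $K$. Let $B_0$ be the edge set of this copy with $E(K)$ removed. For $e\in E(K)$, let $K'_e\in\mathcal D'$ be the clique containing $e$, and put $P'_e=E(K'_e)\setminus\{e\}$. Each $K'_e$ meets $K$ exactly in the ends of $e$, so the $P'_e$ are disjoint subsets of $B_0$. The set $B_0$ decomposes using $\mathcal D$, and $B_0\setminus\bigcup_eP'_e$ decomposes using $\mathcal D'$.

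Now let $e\in E(K)$ join parts $i$ and $j$. Attach a fresh copy $\Omega_e$ of $\Omega$ by identifying the cliques of the polynomials $0$ and $(t-i)(t-j)$ with $K_e$ and $K'_e$ respectively. Put
$$B_e=E(\Omega_e)\setminus\big(E(K_e)\cup E(K'_e)\big).$$
Then $B_e\cup P_e$ decomposes using $\mathcal D'$, and $B_e\cup P'_e$ decomposes using $\mathcal D$.

An edge of $B_e$ either has an end belonging only to $\Omega_e$, or joins $V(K_e)\setminus e$ to $V(K'_e)\setminus e$. Hence $B_0$ and the sets $B_e$ are pairwise disjoint, and their union $B$ satisfies (1). For (2), use the partitions
$$B=\Big(B_0\setminus\bigcup_eP'_e\Big)\cup\bigcup_e(B_e\cup P'_e),\qquad B\cup P=B_0\cup\bigcup_e(B_e\cup P_e).\qquad∎$$

Labelling the vertices of a $k$-partite graph by elements of $G$ turns them into points. This sends graph edges to elements of $E$, and cliques to blocks.

**Proposition 6 (absorber).** *Let $R\subseteq\operatorname{supp}w$ be non-empty, with $|R|=O(n/\log^5n)$. There is a set $A\subseteq\operatorname{supp}w\setminus R$ of size $o(n)$ such that $A+L$ is decomposable for every divisible $L\subseteq R$.*

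*Proof.* Take $\mathcal H$ and $\pi$ from Lemma 4. The total number of vertices and hyperedges is $N=O(n/\log^2n)$. For each hyperedge $f$, fix $x^f\in G^k$ with $\langle x^f\rangle=\pi(f)$. The coordinates of $x^f$ are pairwise separated.

For each vertex $z$, write $\pi(z)=[g]_{ij}$ with $i<j$. We shall choose $y^z\in G^k$ with $y^z_i=1$ and $y^z_j=g$, and put
$$P_z=\langle y^z\rangle\setminus\{\pi(z)\}.$$
If $z\in f$, the left translate $x^f_iy^z$ defines the same block as $y^z$ and agrees with $x^f$ in coordinates $i$ and $j$. Thus $x^f$ and these $r$ translates label a flower. The edge set $P$ of this flower maps to $\sum_{z\in f}P_z$.

Choose the free coordinates of all the $y^z$ one at a time, by Lemma 1, so that:

- the sets $P_z$ are pairwise disjoint subsets of $\operatorname{supp}w\setminus R$;
- within each flower, all labels are pairwise separated.

The earlier coordinates of $y^z$ are pairwise separated, since they span clean edges. At each step the first condition forbids $O(N)$ edges, and the second forbids $O(N|Z|)$ labels. Both numbers are $o(n)$, so Lemma 1 applies.

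Next, for each hyperedge $f$, extend the labelling of its flower to the gadget of Lemma 5, one vertex at a time. Apply Lemma 1 to the already labelled $B$-neighbours of the new vertex. Keep all labels within the gadget pairwise separated, and avoid $R$ and all edges used earlier. Again only $o(n)$ edges and labels are forbidden.

Every edge of $B$ has an end outside the flower, so it is handled at one of these steps. Hence $B$ maps injectively to a set $B_f\subseteq\operatorname{supp}w\setminus R$, and all the sets $B_f$ and $P_z$ are pairwise disjoint. By Lemma 5, both $B_f$ and $B_f+\sum_{z\in f}P_z$ are decomposable.

Put $A=\sum_zP_z+\sum_fB_f$, so that $|A|=O(N)$. Given a divisible $L\subseteq R$, let $M$ be a perfect matching of $\mathcal H-\{z_e:e\in L\}$. Then
$$A+L=\sum_{e\in L}(e+P_{z_e})+\sum_{f\in M}\Big(B_f+\sum_{z\in f}P_z\Big)+\sum_{f\notin M}B_f,$$
and every summand is decomposable. ∎

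## 5. An approximate decomposition

We need a leftover much smaller than the typicality error. To get it, we first find an exact fractional decomposition with nearly constant weights.

**Lemma 7.** *Let $w\le C$ be balanced and typical. Then $w$ is the sum of a decomposable vector and a vector $u\ge0$ with $\|u\|=O(n^{1-\gamma})$, where $\gamma=\gamma(k)>0$.*

*Proof.* Changing $p$ by $o(1)$, we may assume that every class has total weight exactly $pn$. Put $W=w/p$. We consider real functions $\phi$ on $\operatorname{supp}w$, extended by zero to $E$ when necessary. For a class $\alpha$, define
$$\mu_\alpha(\phi)=\frac1n\sum_{e\in\alpha}W(e)\phi(e),\qquad |\phi|_1=\sum_\alpha\mu_\alpha(|\phi|),\qquad|\phi|_\infty=\max|\phi|.$$
Let $\mathcal F$ be the space of functions for which all $\mu_\alpha(\phi)$ are equal, and denote the common value by $\mu(\phi)$. This space contains the constants.

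*Step 1: an operator.* Averaging over the blocks $q$ through $e$, define
$$(T\phi)(e)=\mathbb E_{q\ni e}\Big[\prod_{e'\in q\setminus\{e\}}W(e')\cdot\sum_{e'\in q}\phi(e')\Big].$$
The value $\mu_\alpha(T\phi)=\mathbb E_q\big[\prod_{e\in q}W(e)\sum_{e\in q}\phi(e)\big]$ does not depend on $\alpha$. So $T$ maps $\mathcal F$ to itself.

Let $d=T(1/r)$. Applying (1) successively to the $k-2$ free coordinates of a block through $e$ gives $d(e)=1+o(1)$, uniformly in $e$. Here we use that a partial tuple of non-zero weight has pairwise separated coordinates.

We shall show that $T$ has a bounded inverse on $(\mathcal F,|\cdot|_\infty)$. Let $T_0\phi=\phi+(r-1)\mu(\phi)$. Its inverse is $\phi\mapsto\phi-(1-1/r)\mu(\phi)$, which is bounded in both norms. Write $q_\beta$ for the edge of $q$ in class $\beta$. Then $(T-T_0)\phi=(d-1)\phi+J\phi$, where for $e\in\alpha$,
$$(J\phi)(e)=\sum_{\beta\ne\alpha}\Big(\mathbb E_{q\ni e}\Big[\phi(q_\beta)\prod_{e'\in q\setminus\{e\}}W(e')\Big]-\mu_\beta(\phi)\Big).$$

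*Step 2: two estimates.* We claim that
$$|J\phi|_\infty=O(|\phi|_1),\qquad|J\phi|_1\le o(1)\,|\phi|_\infty.\tag{4}$$
The first estimate holds because $W$ is bounded and, given $e\in q$, the edge $q_\beta$ is uniform in $\beta$.

For the second, fix $i\ne j$ and put $F(x,y)=W([x^{-1}y]_{ij})-1$. By (1), $\mathbb E_yF(x,y)F(x',y)=o(1)$ for separated $x,x'$. All but an $o(1)$ proportion of pairs are separated. So for any $a,b:G\to[-1,1]$, Cauchy–Schwarz gives
$$|\mathbb E_{x,y}\,a(x)b(y)F(x,y)|^2\le\mathbb E_{x,x'}\big|\mathbb E_yF(x,y)F(x',y)\big|=o(1).\tag{5}$$

Now let $\alpha\ne\beta$ and $|\xi|_\infty,|\phi|_\infty\le1$, and consider
$$\mathbb E_q\Big[\xi(q_\alpha)\phi(q_\beta)\prod_{e\in q}W(e)\Big],$$
where $q=\langle x\rangle$ for a uniform $x\in G^k$. Replace the factors $W$ from classes other than $\alpha,\beta$ by $1$, one at a time. When treating the class $\{i,j\}$, condition on all coordinates except $x_i,x_j$. Every other factor then depends on at most one of $x_i,x_j$, so by (5) the error is $o(1)$.

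The final expression equals $\mu_\alpha(\xi)\mu_\beta(\phi)$, because $q_\alpha$ and $q_\beta$ are independent. Summing over $\beta$ gives $\mu_\alpha(\xi\cdot J\phi)=o(1)$. Taking $\xi$ to be the sign of $J\phi$ proves (4).

*Step 3: exact weights.* Put $S=T_0^{-1}(T-T_0)$. By (4),
$$|S\phi|_1\le o(1)|\phi|_\infty,\qquad |S\phi|_\infty\le o(1)|\phi|_\infty+O(|\phi|_1).$$
Thus, on $(\mathcal F,|\cdot|_\infty)$, the operator $S$ has norm $O(1)$ and $S^2$ has norm $o(1)$. So $T=T_0(I+S)$ has the bounded inverse $(I-S)(I-S^2)^{-1}T_0^{-1}$. The function
$$\psi=1/r+T^{-1}(1-d)$$
satisfies $T\psi=1$ exactly, and $\psi=1/r+o(1)$ uniformly.

*Step 4: the nibble.* Form an $r$-uniform hypergraph whose vertices are $w(e)$ copies of each edge $e$. Its hyperedges are all ways of choosing a block and one copy of each of its edges. Retain each hyperedge over a block $q$ independently with probability
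$$\tfrac12\sum_{e\in q}\psi(e)=\tfrac12+o(1).$$
Since $T\psi=1$, every vertex has expected degree exactly $\Delta_0=\frac12p^{r-1}n^{k-2}$. By Chernoff's inequality, there is an outcome in which every degree is $(1\pm n^{-1/3})\Delta_0$.

This hypergraph has $\Theta(n)$ vertices, $\Theta(n^{k-1})$ hyperedges, and codegrees $O(n^{k-3})$. Apply the nibble theorem with $\delta=1/k$ and $\Delta=(1+n^{-1/3})\Delta_0$. The resulting matching misses a proportion $O(\Delta^{-\varepsilon}+n^{-1/3})$ of the vertices, as required. ∎

## 6. Proof of Theorem D

A *petal* of an edge $e$ is a set $q\setminus\{e\}$, where $q$ is a block containing $e$. By repeated use of Lemma 1, each $e\in\operatorname{supp}w$ has $\Omega(n)$ pairwise disjoint petals inside $\operatorname{supp}w$.

Put $\rho=(\log n)^{-5}$, and select each edge of $\operatorname{supp}w$ independently with probability $\rho$. By Chernoff's inequality, we obtain a set $R$ of size $O(\rho n)$ containing $\Omega(\rho^{r-1}n)$ pairwise disjoint petals of every $e\in\operatorname{supp}w$. Add $O(\rho n)$ further edges of $\operatorname{supp}w$ to make $R$ balanced.

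Take $A$ from Proposition 6. The case $L=\varnothing$ shows that $A$ is decomposable. So $w-R-A$ is non-negative, balanced and typical. By Lemma 7, it is the sum of a decomposable vector and some $u\ge0$ with $\|u\|=O(n^{1-\gamma})$.

For each edge of $u$, counted with multiplicity, choose a petal in $R$ disjoint from those already chosen. This is possible because $r\|u\|=o(\rho^{r-1}n)$. Each edge forms a block with its petal.

Let $L$ be the unused part of $R$. Then $w-A-L$ is decomposable. Since $w$ and $A$ are divisible, so is $L$. By Proposition 6, $A+L$ is decomposable, and hence so is $w$. ∎

## 7. Proof of Theorem A

Let $s=\sum_{g\in G}\bar g$. Inversion shows that $2s=0$. It is classical that $s\ne0$ exactly when the Sylow 2-subgroups of $G$ are non-trivial and cyclic ([13]; see also [6, §1]). So the condition in Theorem A says that $\lambda s=0$.

A $(G,k;\lambda)$ difference matrix exists exactly when the constant function $\lambda$ on $E$ is decomposable. If it is, then $\sigma_{12}+\sigma_{23}=\sigma_{13}$ gives $\lambda s=0$.

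Conversely, suppose $\lambda s=0$. By concatenating matrices, it suffices to treat $\lambda\in\{1,2\}$. Put $Z=\{1\}$. Let $w$ equal $\lambda$ on clean edges and $0$ elsewhere. Then $w$ is $(Z,\lambda,h,O(1/n))$-typical. It is balanced, and every $\sigma_{ij}(w)$ equals $\lambda s=0$. By Theorem D, $w$ is decomposable. Adding $\lambda$ copies of the block $\langle1,\dots,1\rangle$ completes the matrix. ∎

## 8. Difference families and cyclic designs

**Proposition 8.** *Fix $k\ge3$, $\lambda\ge1$ and $K$, and let $G$ be sufficiently large. Let $\nu:G\to\{0,\dots,\lambda\}$ satisfy $\nu(1)=0$ and $\nu(g)=\nu(g^{-1})$. Suppose that $\nu$ is even on involutions and equals $\lambda$ on all but at most $K$ elements. Then there is a list of $k$-subsets whose differences cover each $g$ exactly $\nu(g)$ times if and only if*

(i) *$k(k-1)$ divides $\sum_g\nu(g)$, and*

(ii) *when $k$ is odd, $4$ divides $\sum_{g\notin H}\nu(g)$ for every subgroup $H$ of index 2.*

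*Proof.* A $k$-set has $k(k-1)$ differences. If it has $a$ elements in $H$, then $2a(k-a)$ of its differences lie outside $H$. This proves necessity.

For sufficiency, allow implied constants to depend on $\lambda$ and $K$. Give each inverse pair $\{g,g^{-1}\}$ a supply of $\nu(g)$ *tokens*, or $\nu(g)/2$ tokens if $g$ is an involution. A $k$-set uses one token for each of its $r$ unordered pairs of elements. We must use every token exactly once.

Let $Z$ consist of $1$ and all elements with more than $2n/\log n$ square roots. Then $Z=Z^{-1}$ and $|Z|\le\log n$.

For $x\ne x'$, call $y$ *bad for $\{x,x'\}$* if $x^{-1}y$ and $x'^{-1}y$ belong to the same inverse pair. This is equivalent to $(x^{-1}y)^2=x^{-1}x'$. So a separated pair has $o(n)$ bad elements.

In fact, every pair has at most $7n/8$ bad elements. To see this, suppose $g$ has more than $7n/8$ square roots. By the union bound, there are $a,b,c$ such that $a^{-1},a,b,c,ab,ac,bc,abc$ all square to $g$. Then $g^2=1$, the element $g$ commutes with $a,b,c$, and any two of $a,b,c$ have commutator $g$. Hence $g=(abc)^2=g^3a^2b^2c^2=g^6=1$.

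*Step 1: remove the tokens in $Z$.* For each token of a pair $\{g,g^{-1}\}\subseteq Z$, we build a $k$-set using that token. Start with $\{1,g\}$ and add elements one at a time. Require that each new element is not bad for any two earlier ones. Require also that its differences with the earlier elements lie outside $Z$ and still have unused tokens.

Only the initial pair fails to be separated, and only $O(\log n)$ inverse pairs are ever unavailable. So at most $7n/8+o(n)$ choices are excluded at each step, and the construction succeeds.

Replace $\nu$ by the remaining multiplicities. It still satisfies (i) and (ii), by the necessity argument. It now vanishes on $Z$ and equals $\lambda$ on all but $O(\log n)$ elements.

*Step 2: place the tokens at random.* Fix a representative $g$ of each inverse pair. Place each of its tokens on the edge $[g]_{ij}$, choosing the ordered pair $(i,j)$ of distinct indices uniformly and independently. Let $w(e)\le\lambda$ be the number of tokens on $e$. Whenever $\nu(g)=\lambda$, including when $g$ is an involution,
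$$\mathbb E\,w([g]_{ij})=p:=\frac{\lambda}{k(k-1)}.$$

Consider a sum in (1). For all but $o(n)$ values of $y$, its factors involve distinct inverse pairs on which $\nu=\lambda$, so they are independent with mean $p$. The sum therefore has expectation $(p^s+o(1))n$. Moving one token changes it by $O(1)$.

By McDiarmid's inequality and a union bound over the $O(n^h)$ sums, there is a placement for which $w$ is typical and the class totals differ by $O(n^{2/3})$. By (i), the number of tokens is divisible by $r$. So moving $O(n^{2/3})$ tokens makes $w$ balanced, and it remains typical.

*Step 3: make $w$ divisible.* Let $i,i',j$ be distinct and let $d\notin Z$. Apply Lemma 1 to the points $(i,1)$ and $(i',d^{-1})$. This gives $g$ such that $[g]_{ij}$ and $[dg]_{i'j}$ both carry tokens. Move one token from each, to $[g]_{i'j}$ and $[dg]_{ij}$ respectively. This swap preserves balance, adds $\bar d$ to $\sigma_{ij}$, and subtracts $\bar d$ from $\sigma_{i'j}$. Every element of $G$ is a product of two elements outside $Z$, so two swaps achieve this for any element of $G^{\rm ab}$.

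Let $\mathbf e_{ij}$, for $i<j$, be the standard basis of $\mathbb Z^r$, and put $\mathbf e_{ji}=-\mathbf e_{ij}$. The vectors $\mathbf e_{ij}-\mathbf e_{i'j}$ generate the subgroup of vectors with even coordinate sum. Indeed, they lie in that subgroup. Modulo them, $\mathbf e_{ij}$ equals an element $c_j$ depending only on $j$, and $c_i=-c_j$ for all $i\ne j$. As $k\ge3$, the quotient has order at most two.

It follows that $O(1)$ swaps can add to $(\sigma_{ij})_{i<j}$ any vector whose coordinate sum lies in $2G^{\rm ab}$. These swaps preserve typicality. Put $\tau=\sum_{i<j}\sigma_{ij}(w)$.

- Suppose $k$ is even. Choose $\bar y_k=\tau$ and $\bar y_i=0$ for $i<k$. Then $\sum_{i<j}(\bar y_j-\bar y_i)=(k-1)\tau\equiv\tau\pmod{2G^{\rm ab}}$. So we can arrange that $\sigma_{ij}=\bar y_j-\bar y_i$ for all $i<j$.
- Suppose $k$ is odd. Let $\chi:G\to\mathbb Z_2$ be a surjective homomorphism with kernel $H$. Then $\chi(\tau)$ is the parity of the number of tokens outside $H$. This number is $\frac12\sum_{g\notin H}\nu(g)$, which is even by (ii). Hence $\tau\in2G^{\rm ab}$, and we can arrange that every $\sigma_{ij}$ is zero.

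Now Theorem D decomposes $w$ into blocks $\langle x\rangle$. These blocks are clean, so each gives a $k$-set $\{x_1,\dots,x_k\}$. Together these sets use every remaining token exactly once. ∎

**Proof of Theorem B.** Take $\nu=\lambda$ on $G\setminus\{1\}$. Conditions (i) and (ii) become the two conditions of the theorem, so these are necessary. If $n$ is even, the first condition forces $\lambda$ to be even, as required at involutions.

For a given $G$, the admissible values of $\lambda$ are the multiples of a least one. This least value divides $2k(k-1)$, which is always admissible. Apply Proposition 8 to the least value and repeat the resulting family. The threshold for $n$ then depends only on $k$. ∎

**Proof of Theorem C.** (1) Necessity is standard, and we recall the argument. Suppose a block has a non-trivial stabiliser $N\le\mathbb Z_v$. If the block contained two cosets of $N$, the translation taking one to the other would also fix it, since two points determine a block. So the block is a single coset, and $|N|=k$. Counting the differences covered by the other orbits shows that $k(k-1)$ divides $v-1$ or $v-k$.

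If $v\equiv1\pmod{k(k-1)}$, then $v$ is odd. Take all translates of a difference family given by Theorem B with $\lambda=1$.

If $v\equiv k\pmod{k(k-1)}$, let $N$ be the subgroup of order $k$, and let $\nu$ be the indicator function of $\mathbb Z_v\setminus N$. For odd $k$, the order $v$ is odd. For even $k$, the involution lies in $N$ and (ii) is vacuous. In both cases Proposition 8 applies. The translates of the resulting sets, together with the cosets of $N$, form a cyclic $S(2,k,v)$.

(2) Put $m=\lfloor(v-1)/(k(k-1))\rfloor$. Counting differences shows that a code has at most $m$ members. A code of size $m$ has as its differences a symmetric set $X$ of size $mk(k-1)$, containing neither $0$ nor an involution. Such sets $X$ exist. By Proposition 8, $X$ arises from a code exactly when its indicator function satisfies (ii).

Condition (ii) matters only when $k$ is odd and $v$ is even. It then asks that the number of odd residues in $X$ be divisible by $4$. If $X$ must omit at least one pair $\{g,-g\}$ with $2g\ne0$, we can meet this condition by choosing the parity of one omitted pair.

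No such pair is omitted exactly when $v\equiv2\pmod{k(k-1)}$. In that case $X=\mathbb Z_v\setminus\{0,v/2\}$, and (ii) holds exactly when $v\equiv0,2\pmod8$. When it fails, the same argument with $m-1$ in place of $m$ has pairs to omit, and so gives a code of size $m-1$. ∎
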